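\documentclass[11pt]{amsart}
\usepackage[a4paper,hmargin=3.3cm,vmargin=3.6cm]{geometry}
\usepackage{amsfonts,amssymb,enumitem,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand\C{\mathbb{C}}
\newcommand\R{\mathbb{R}}
\newcommand\Z{\mathbb{Z}}
\newcommand\Hcal{\mathcal{H}}
\newcommand\di{\partial}
\renewcommand\Re{\operatorname{Re}}
\renewcommand\Im{\operatorname{Im}}

\begin{document}

\begin{center}
{\bf\Large Removable sets for bounded minimal surfaces\\ \smallskip and the conformal Calabi--Yau problem}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\bigskip

\begin{quote}
{\small
\noindent{\bf Abstract}\hspace*{0.1cm}
We show that there is an absolute constant $\beta>0$ such that closed sets of vanishing $\beta$-dimensional Hausdorff measure are removable for bounded conformal harmonic maps into $\R^n$, for every $n$. For subsets of a real analytic curve we find the exact criterion: such a set is removable if and only if its Hausdorff measure with gauge $t\log(1/t)$ is zero. It follows that the set of ends of a complete bounded minimal surface of finite genus has Hausdorff dimension at least $\beta$ near each of its points, and that it cannot be the middle-thirds Cantor set. In particular, regularity for the Dirichlet problem does not suffice in the conformal Calabi--Yau problem.

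\smallskip
\noindent{\bf Keywords}\hspace*{0.1cm}
Minimal surface, Calabi--Yau problem, Cantor end, removable singularity, Hausdorff measure, flux.

\smallskip
\noindent{\bf Mathematics Subject Classification (2020)}\hspace*{0.1cm}
53A10, 53C42, 30C85, 31A05.
}
\end{quote}

\section{Introduction}\label{sec:intro}

\noindent The purpose of this paper is to show that the ideal boundary of a bounded minimal surface must be much larger than potential theory requires. A map $X\colon M\to\R^n$ from a Riemann surface is \emph{conformal harmonic} if it is harmonic and $\di X\cdot\di X=0$, where $\di=\di/\di z$ in a local coordinate and the dot is the complex bilinear extension of the Euclidean product. The nonconstant ones parameterize minimal surfaces, possibly with branch points. Here is our first main result.

\begin{theorem}\label{th:dimension}
There is a constant $\beta\in(0,1)$ with the following property. Let $R$ be a Riemann surface and $E\subset R$ be a closed subset whose Hausdorff measure $\Hcal^\beta(E)$ vanishes. Then, for every $n\ge2$, every bounded conformal harmonic map $R\setminus E\to\R^n$ extends to a conformal harmonic map $R\to\R^n$.
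\end{theorem}

The proof is given in Section \ref{sec:dimension}. Nothing is assumed about the area, the curvature, the flux, or the branch points of the map, nor about the geometry of $E$. We do not determine the largest admissible $\beta$; the one produced by the proof is small. The statement fails for $\beta=1$, by Theorem \ref{th:curve} below.

We call a closed nowhere dense set $E\subset R$ \emph{removable} if, for every open set $V\subset R$ and every $n\ge 2$, each bounded conformal harmonic map $V\setminus E\to\R^n$ extends harmonically to $V$. The extension is then conformal by continuity. Two classical facts frame this notion (see Carleson \cite{Carleson}). Sets of logarithmic capacity zero are exactly those which are removable for bounded harmonic functions, so they are removable in our sense. Sets of positive analytic capacity are not, because holomorphic functions are conformal harmonic maps. Theorem \ref{th:dimension} concerns the gap between the two, since every closed set of positive Hausdorff dimension has positive logarithmic capacity. Note that $E$ is measured in the conformal parameter. The removability theorems for the minimal surface equation (see Nitsche \cite{Nitsche}) measure it in the plane over which the surface is a graph, which is a different matter.

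The question arises in the conformal Calabi--Yau problem, which asks which open Riemann surfaces admit a complete bounded conformal minimal immersion into $\R^n$; see \cite[Ch.\ 7]{AFL}. Nadirashvili \cite{Nadirashvili} proved that the disc does. Alarc\'on, Drinovec Drnov\v sek, Forstneri\v c, and L\'opez \cite{ADFL} extended this to all bordered Riemann surfaces, and Alarc\'on and Forstneri\v c \cite{AF} to surfaces of finite genus with countably many ends, none of which is a point end. Point ends can nevertheless occur. Forstneri\v c \cite{Forstneric} showed that every compact Riemann surface contains a Cantor set whose complement admits such an immersion into $\R^3$; see also Alarc\'on \cite{Alarcon}. These Cantor sets are produced by the construction. This leaves open whether the Cantor set can be prescribed once the obstructions from potential theory are excluded, and whether it can have Hausdorff dimension zero. Both questions have a negative answer, in every codimension.

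\begin{corollary}\label{co:CY}
Let $E$ be a closed subset of a Riemann surface $R$ such that $R\setminus E$ is a domain which admits a complete bounded conformal minimal immersion into $\R^n$ for some $n\ge3$. The following hold for every open set $V\subset R$ meeting $E$.
\begin{enumerate}[label=\rm(\roman*)]
\item $\Hcal^\beta(E\cap V)>0$.
\item If $E\cap V$ lies on a smooth curve, then it has positive length.
\end{enumerate}
\end{corollary}

By a smooth curve we mean an embedded one-dimensional submanifold of class $C^\infty$. The corollary rules out all self-similar Cantor sets of dimension less than $\beta$, as well as the middle-thirds Cantor set placed in any coordinate disc. Their complements are regular for the Dirichlet problem, so they carry bounded harmonic maps with arbitrary continuous boundary values.

Our second main result gives a complete description of the removable subsets of an analytic curve. We write $\Hcal^h$ for the Hausdorff measure with the gauge
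\[
	h(t)=t\log\frac1t,\qquad 0<t\le 1/e.
\]

\begin{theorem}\label{th:curve}
Let $E$ be a closed subset of a Riemann surface $R$ which is contained in a smooth curve $\Gamma\subset R$.
\begin{enumerate}[label=\rm(\roman*)]
\item If $\Hcal^h(E)=0$, then $E$ is removable.
\item If $\Hcal^h(E)>0$ and $\Gamma$ is real analytic, then there are a disc $V\subset R$ and a bounded conformal minimal immersion $V\setminus E\to\R^3$ which has no harmonic extension to $V$.
\end{enumerate}
\end{theorem}

On a line the threshold is therefore neither that of harmonic functions (capacity zero) nor that of holomorphic functions (length zero).

The mechanism behind Theorem \ref{th:dimension} is the period condition. On an annulus, the coefficient $c_0$ of $1/z$ in the Laurent series of $\di X$ is a \emph{real} vector, a multiple of the flux. Hence $c_0\cdot c_0=|c_0|^2$, and the equation $\di X\cdot\di X=0$ bounds the flux by the other coefficients. This use of the Laurent series is familiar from the work of Osserman and Schiffer on minimal annuli \cite{OssermanSchiffer}. However, a set of small dimension need not leave any thick annulus free at a given scale, and conformality is not preserved under uniform limits of maps with singularities. In Section \ref{sec:lemma} we prove a version of the flux estimate which needs conformality along a single circle only. It relies on localizing $\Delta X$ in the manner of Vitushkin \cite{Vitushkin}. In Section \ref{sec:dimension} the circle is found by an induction on scales.

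Part (i) of Theorem \ref{th:curve} is proved in Section \ref{sec:curve}, by a reflection argument and a maximum principle of the type studied by Dahlberg \cite{Dahlberg}. Part (ii) and Corollary \ref{co:CY} are proved in Section \ref{sec:examples}. The examples have zero-free Weierstrass data built from measures with modulus of continuity $t\log(1/t)$. The slow decay of the inner functions of such measures goes back to Shapiro \cite{Shapiro}.

\section{A flux estimate for concentrated singularities}\label{sec:lemma}

\noindent We write $B(b,r)$ for the open disc in $\C$ with center $b$ and radius $r$, and $B^*=B(b,10r)$ when $B=B(b,r)$. Let $N(z)=\frac1{2\pi}\log|z|$, so that $\Delta N=\delta_0$ and $4\pi\di N=1/z$. We fix a function $\chi\in C_c^\infty(B(0,1))$ which equals $1$ on $B(0,3/4)$. In this section and the next, $C$ denotes absolute constants. In particular, they do not depend on $n$.

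Let $U\subset\C$ be open, let $X\in L^\infty(U,\R^n)$, and let $T=\Delta X$ in the sense of distributions. We put $\langle T,\varphi\rangle=\int X\cdot\Delta\varphi\in\R$ for test functions $\varphi$ with values in $\R^n$, and $\langle T,\varphi\rangle=\int X\Delta\varphi\in\C^n$ for those with values in $\C$.

\begin{definition}\label{def:W}
For a disc $B$ of radius $r$ with $\overline{B^*}\subset U$ we set
\begin{align*}
	s(B)&=\sup\big\{\langle T,\varphi\rangle:\ \varphi\in C_c^\infty(B,\R^n),\ |\Delta\varphi|\le r^{-2}\big\},\\
	\omega(B)&=r^{-2}\inf_{v\in\R^n}\int_{B^*}|X-v|,
	\qquad\qquad W(B)=\frac{s(B)^2}{\omega(B)},
\end{align*}
with the convention that $W(B)=0$ if $\omega(B)=0$.
\end{definition}

Thus $s(B)$ measures the failure of harmonicity and $\omega(B)$ the oscillation. By Weyl's lemma, $s(B)=0$ if and only if $X$ agrees almost everywhere on $B$ with a harmonic map. The three quantities are invariant under translations and dilations of the variable, and
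\begin{equation}\label{eq:trivial}
	W(B)\le s(B)\le\omega(B)\le100\pi\|X\|_\infty.
\end{equation}
For a smooth function $\psi$ we write
\[
	[\psi]_B=\sup_B\big(|\psi|+r|\nabla\psi|+r^2|\Delta\psi|\big).
\]
We shall repeatedly use the evident inequalities
\begin{equation}\label{eq:test}
	[\psi_1\psi_2]_B\le C[\psi_1]_B[\psi_2]_B,\qquad
	|\langle T,\varphi\rangle|\le C[\varphi]_B\,s(B)\quad\text{for }\varphi\in C_c^\infty(B).
\end{equation}
The functions $\varphi$ in the definition of $s(B)$ satisfy $[\varphi]_B\le C$, since $\nabla\varphi=\nabla N*\Delta\varphi$.

The next lemma says that if the singularities of a conformal harmonic map are essentially concentrated in a small disc, then $W$ is much larger on that disc.

\begin{lemma}\label{lem:flux}
The following holds whenever $\lambda>0$ is smaller than an absolute constant. Let $B=B(0,1)$ satisfy $\overline{B^*}\subset U$, let $a\in B(0,2)$, and put $B_0=B(a,\lambda)$,
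\[
	\chi_0(z)=\chi\Big(\frac{z-a}\lambda\Big),\qquad
	\eta(z)=\chi\Big(\frac{z-a}4\Big)-\chi_0(z),\qquad
	Q=N*(\eta T).
\]
Assume that:
\begin{enumerate}[label=\rm(\alph*)]
\item $\int_{B(a,3)}|Q|\le\lambda^3s(B)$.
\item For some $\rho\in[1/2,1]$ the map $X$ is conformal harmonic near the circle $\{|z-a|=\rho\}$, and $|\di Q|\le\lambda^3s(B)$ on this circle.
\item $W(B_0)\le\lambda^{-1/4}W(B)$.
\end{enumerate}
Then $s(B)=0$.
\end{lemma}

\begin{proof}
Write $s=s(B)$, $\omega=\omega(B)$, and $s_0=s(B_0)$, and suppose that $s>0$. Set
\[
	P=N*(\chi_0T),\qquad H=X-P-Q.
\]
Since $\chi_0+\eta=1$ on $B(a,3)$, the map $H$ is harmonic there. Note that $B\subset B(a,3)\subset B^*$. Consider the moments
\[
	c_k=\big\langle T,\chi_0\,(z-a)^k\big\rangle\in\C^n,\qquad k\ge0.
\]
The vector $c_0$ is real, and \eqref{eq:test} gives
\begin{equation}\label{eq:ck}
	|c_k|\le C(k+1)\lambda^ks_0.
\end{equation}

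We first bound $s$ in terms of $c_0$. If $\varphi$ is as in the definition of $s(B)$, then
\[
	\langle T,\varphi\rangle=c_0\cdot\varphi(a)+\big\langle T,\chi_0(\varphi-\varphi(a))\big\rangle+\int Q\cdot\Delta\varphi,
\]
and $[\varphi-\varphi(a)]_{B_0}\le C\lambda$. By (a), the last integral is at most $\lambda^3s$. Taking the supremum over $\varphi$ and absorbing this term, we get
\begin{equation}\label{eq:s}
	s\le C(|c_0|+\lambda s_0)\le Cs_0.
\end{equation}

Next we estimate $\omega(B_0)$. For $f\in C_c^\infty(B(a,3),\R^n)$ with $|f|\le1$ we have $\int P\cdot f=\langle T,\chi_0(N*f)\rangle$ and $[N*f]_{B_0}\le C$. Hence $\int_{B(a,3)}|P|\le Cs_0$. Together with (a), \eqref{eq:trivial}, and the interior estimate for harmonic maps, this yields
\begin{equation}\label{eq:H}
	|\nabla H|\le C(\omega+s_0)\quad\text{on }B(a,2).
\end{equation}
The same argument applies at the scale $\lambda$. With $N_\lambda(z)=N(z/\lambda)$, we have $[N_\lambda*f]_{B_0}\le C$ for $f\in C_c^\infty(B_0^*,\R^n)$ with $|f|\le\lambda^{-2}$. Therefore
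\[
	\lambda^{-2}\int_{B_0^*}\Big|P-\frac{\log\lambda}{2\pi}\,c_0\Big|\le Cs_0.
\]
Adding the contributions of $H$, $P$, and $Q$, we find that
\[
	\omega(B_0)\le C\lambda(\omega+s_0)+Cs_0+\lambda s\le C(\lambda\omega+s_0).
\]
Condition (c) now gives
\[
	s_0^2=W(B_0)\,\omega(B_0)\le C\lambda^{3/4}s^2+C\lambda^{-1/4}\,\frac{s^2s_0}{\omega}.
\]
In view of \eqref{eq:s}, the first term on the right is at most $s_0^2/2$ when $\lambda$ is small, and $s_0>0$. Thus $s_0\,\omega\le C\lambda^{-1/4}s^2$. Since $s\le\omega$ and $s\le Cs_0$, it follows that
\begin{equation}\label{eq:comparable}
	\omega+s_0\le C\lambda^{-1/4}s.
\end{equation}

Finally we use conformality. On the annulus $\lambda<|z-a|<3$ we have
\[
	\Psi:=4\pi\di(P+H)=\sum_{k\ge0}c_k(z-a)^{-k-1}+\sum_{k\ge0}d_k(z-a)^k,
\]
where $|d_k|\le C(\omega+s_0)$ by \eqref{eq:H}. On the circle in (b) we have $|\Psi|\le C(\omega+s_0)$, and $\Psi+4\pi\di Q=4\pi\di X$ is a null vector. So $|\Psi\cdot\Psi|\le C\lambda^3(\omega+s_0)^2$ there. Cauchy's estimate for the coefficient of $(z-a)^{-2}$ in $\Psi\cdot\Psi$ reads
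\[
	\Big|c_0\cdot c_0+2\sum_{k\ge1}c_k\cdot d_{k-1}\Big|\le C\lambda^3(\omega+s_0)^2.
\]
As $c_0$ is real, \eqref{eq:ck} and \eqref{eq:comparable} imply that
\[
	|c_0|^2\le C\lambda(\omega+s_0)^2\le C\lambda^{1/2}s^2.
\]
Inserting this and \eqref{eq:comparable} into \eqref{eq:s} gives $s\le C\lambda^{1/4}s$, which is impossible for small $\lambda$.
\end{proof}

\section{A removability theorem for sets of small dimension}\label{sec:dimension}

\noindent We now derive Theorem \ref{th:dimension} from a quantitative statement. The Hausdorff content $\Hcal^\beta_\infty(A)$ of a set $A\subset\C$ is the infimum of $\sum_jr_j^\beta$ over the countable coverings of $A$ by open discs of radii $r_j$. For $0<\beta\le1$, a disc of radius $r$ has content $r^\beta$.

\begin{theorem}\label{th:quantitative}
There are absolute constants $\beta\in(0,1)$ and $\varepsilon>0$ with the following property. Let $U\subset\C$ be open, $E\subset U$ be a relatively closed set of area zero, and $X\colon U\setminus E\to\R^n$ be a conformal harmonic map with $|X|\le\varepsilon$. Then every disc $B$ of radius $r$ with $\overline{B^*}\subset U$ satisfies
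\[
	W(B)^{4\beta}\le r^{-\beta}\,\Hcal^\beta_\infty\big(E\cap\overline{B^*}\big).
\]
\end{theorem}

\begin{proof}
Fix $\lambda\le10^{-4}$ for which Lemma \ref{lem:flux} holds. Put $\tau=\lambda/100$ and $\varepsilon=\tau/(100\pi)$, so that $W\le\tau$ on all discs by \eqref{eq:trivial}. We take $\beta=1/(8q)$, where $q\ge8$ is a large number to be specified in terms of $\lambda$ alone.

Let $D$ be a disc with $\overline{D^*}\subset U$, and let $G$ be an open set containing the compact set $E\cap\overline{D^*}$. It is enough to prove that
\begin{equation}\label{eq:claim}
	W(B)^{4\beta}\le r^{-\beta}\,\Hcal^\beta_\infty(G\cap B^*)
\end{equation}
for every disc $B$ with $B^*\subset D^*$, where $r$ is the radius of $B$. Indeed, the theorem follows by taking $B=D$ and letting $G$ be the union of an almost optimal covering of $E\cap\overline{D^*}$.

Inequality \eqref{eq:claim} holds for all $r$ below a positive number depending on $G$. For such $r$, either $B$ misses $E$ and then $W(B)=0$, or $B^*\subset G$ and then the right-hand side is at least $1$. By induction, it therefore suffices to prove \eqref{eq:claim} for a disc $B$ of radius $r$ assuming it for all discs of radius at most $r/2$. After an affine change of variable, $B=B(0,1)$. Write $s=s(B)$, $\omega=\omega(B)$, and $W=W(B)$.

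Suppose that \eqref{eq:claim} fails for $B$. Then $s>0$, and $G\cap B^*$ is covered by discs $D_j=B(z_j,r_j)$ such that the numbers $\nu_j=r_j^\beta/W^{4\beta}$ satisfy
\begin{equation}\label{eq:cover}
	\sum_j\nu_j<1,\qquad\text{and hence}\qquad \sum_jr_j=W^4\sum_j\nu_j^{1/\beta}\le\tau.
\end{equation}
For a disc $B'=B(b,t)$ with $|b|\le7$ and $t\le\lambda$, let $\nu(B')$ be the sum of the $\nu_j$ over those $j$ for which $D_j$ meets $(B')^*$. The inductive hypothesis gives
\begin{equation}\label{eq:Wsmall}
	W(B')\le t^{-1/4}\,\nu(B')^{2q}\,W.
\end{equation}
Since $\omega(B')\le t^{-2}\omega$, we deduce that
\begin{equation}\label{eq:ssmall}
	s(B')\le t^{-2}\,\nu(B')^q\,s.
\end{equation}
We shall find a point $a$ for which the hypotheses of Lemma \ref{lem:flux} hold. This contradicts $s>0$.

\smallskip
\noindent\emph{Choice of the point $a$.} Consider the discs $B_i=B(b_i,\tau)$, $i\ge 1$, with centers in the lattice $\tau\Z^2$. Take a smooth partition of unity $\theta_i\in C_c^\infty(B_i)$ with $[\theta_i]_{B_i}\le C$. Only the discs meeting $B(0,6)$ will be used, and there are at most $C\tau^{-2}$ of them. Call such a disc \emph{light} if $\nu(B_i)\le1/2$, and \emph{heavy} otherwise. By \eqref{eq:ssmall},
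\begin{equation}\label{eq:light}
	\sum_{B_i\text{ light}}s(B_i)\le C\tau^{-4}2^{-q}s.
\end{equation}
If all the $B_i$ meeting $B$ were light, then writing $\varphi=\sum_i\theta_i\varphi$ in the definition of $s$ would give $s\le C\tau^{-4}2^{-q}s$. This is false for large $q$. So some heavy disc meets $B$, and we let $a\in B(0,2)$ be its center. Define $B_0$, $\eta$, and $Q$ as in Lemma \ref{lem:flux}. Condition (c) is the case $B'=B_0$ of \eqref{eq:Wsmall}.

If $B_i$ is heavy, then by \eqref{eq:cover} some $D_j$ meets both $B_i^*$ and $B(a,10\tau)$. Hence $B_i\subset B(a,23\tau)$, and $\eta$ vanishes near the closure of this disc. Therefore all the $B_i$ which meet the support of $\eta$ are light.

\smallskip
\noindent\emph{Condition} (a). For $f\in C_c^\infty(B(a,3),\R^n)$ with $|f|\le1$, inequalities \eqref{eq:test} and \eqref{eq:light} give
\[
	\int Q\cdot f=\sum_i\big\langle T,\theta_i\,\eta\,(N*f)\big\rangle\le C\tau^{-4}2^{-q}s.
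\]
This is at most $\lambda^3s$ if $q$ is large.

\smallskip
\noindent\emph{Condition} (b). Put $t_k=2^{-k}\tau$ for $k\ge0$, let $\rho_j=|z_j-a|$, and define
\[
	m(\rho)=\sum_{k\ge0}t_k^{-1/2}\sum_{j:\,|\rho-\rho_j|<20t_k}\nu_j.
\]
We have $\int m(\rho)\,d\rho\le40\sum_kt_k^{1/2}\le140\sqrt\tau$. By \eqref{eq:cover}, the intervals $|\rho-\rho_j|\le2r_j$ have total length at most $4\tau$. Since $140\sqrt\tau+4\tau<1/2$, there is $\rho\in[1/2,1]$ such that
\[
	m(\rho)\le1\qquad\text{and}\qquad|\rho-\rho_j|>2r_j\ \text{ for all }j.
\]
The circle $\{|z-a|=\rho\}$ lies in $B^*$ and misses every $D_j$. It thus misses $E$, and $X$ is conformal harmonic near it.

Let $z$ be a point of this circle. If $D_j$ meets $B(z,10t_k)$, then $|\rho-\rho_j|<10t_k+r_j$, and so $|\rho-\rho_j|<20t_k$. This shows that $\nu(B(z,t_k))\le t_k^{1/2}$. By \eqref{eq:ssmall},
\begin{equation}\label{eq:goodpoint}
	s(B(z,t_k))\le t_k^{q/2-2}s,\qquad k\ge0.
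\end{equation}
Set $\kappa_k(w)=\chi((w-z)/t_k)$. Since $T$ vanishes near $z$, we may write, with $T$ acting in the variable $w$,
\[
	4\pi\di Q(z)=\Big\langle T,\eta\,\frac{1-\kappa_0}{z-w}\Big\rangle
	+\sum_{k\ge0}\Big\langle T,\eta\,\frac{\kappa_k-\kappa_{k+1}}{z-w}\Big\rangle,
\]
where only finitely many terms are nonzero. The first test function has $[\,\cdot\,]_{B_i}\le C/\tau$ for every $i$, so we can estimate it with the partition of unity and \eqref{eq:light}. The $k$-th test function in the sum is supported in $B(z,t_k)$ and has $[\,\cdot\,]_{B(z,t_k)}\le C/t_k$. Using \eqref{eq:goodpoint}, we obtain
\[
	|\di Q(z)|\le C\Big(\tau^{-5}2^{-q}+\sum_{k\ge0}t_k^{q/2-3}\Big)s
	\le C\big(\tau^{-5}2^{-q}+\tau^{q/2-3}\big)s.
\]
This is at most $\lambda^3s$ if $q$ is large.

The three requirements on $q$ involve only $\lambda$ and absolute constants. We fix $q$ satisfying them, and Lemma \ref{lem:flux} provides the contradiction.
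\end{proof}

\begin{proof}[Proof of Theorem \ref{th:dimension}]
The statement is local, so we may assume that $R=U$ is an open subset of $\C$. After multiplying the map by a constant, we may assume that $|X|\le\varepsilon$. The set $E$ has area zero and $\Hcal^\beta_\infty(E)=0$. Theorem \ref{th:quantitative} gives $s(B)=0$ whenever $\overline{B^*}\subset U$, so $X$ extends harmonically to $U$. The extension is conformal because $U\setminus E$ is dense.
\end{proof}

\section{A removability theorem for subsets of a curve}\label{sec:curve}

\noindent Part (i) of Theorem \ref{th:curve} rests on two lemmas. The first is the only place where conformality is used. From here on, constants may depend on the data.

\begin{lemma}\label{lem:gaps}
Let $V\subset\C$ be open, $\Gamma\subset V$ be a smooth curve, and $E\subset\Gamma$ be a set of length zero which is closed in $V$. If $X\colon V\setminus E\to\R^n$ is a bounded conformal harmonic map, then every point $p\in\Gamma$ has a neighborhood $V'$ such that $\nabla X$ is bounded on $(\Gamma\cap V')\setminus E$.
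\end{lemma}

\begin{proof}
Take a regular parameterization $\gamma$ of $\Gamma$ with $\gamma(0)=p$, and put
\[
	F(x+iy)=\gamma(x)+iy\gamma'(x)-\tfrac12y^2\gamma''(x).
\]
Choose a disc $D$ centered at $0$ so small that $F$ is a diffeomorphism from a neighborhood of $\overline D$ into $V$, under which $\Gamma$ corresponds to the real axis. We have
\[
	F_{\bar z}=-\tfrac14y^2\gamma'''(x),\qquad F_{z\bar z}=O(|y|).
\]
Let $Y=X\circ F$ and write $w=F(z)$. The interior estimates for bounded harmonic functions give $X_w=O(|y|^{-1})$ and $X_{ww}=O(|y|^{-2})$ at the point $w$. Consequently,
\[
	Y_{z\bar z}=2\Re\big(X_{ww}F_zF_{\bar z}+X_wF_{z\bar z}\big)
\]
is bounded on $D\setminus\R$.

The map $Z(z)=Y(z)-Y(\bar z)$ is bounded on $D\setminus\R$, and its Laplacian $f$ there is bounded and odd in $y$. Extend $f$ by zero. The potential $N*f$ is of class $C^1$ and odd in $y$, so it vanishes on $\R$. Thus $Z-N*f$ is bounded and harmonic on the upper half of $D$, and it tends to zero at almost every point of the diameter. By the Poisson representation it tends to zero at every point of the open diameter, and hence extends harmonically to $D$ by reflection. It follows that $\nabla Z$ is bounded near $0$.

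At a real point $x$ with $F(x)\notin E$ the map $Y$ is smooth and $Z_y=2Y_y$. Moreover, $X$ is conformal and $F_{\bar z}(x)=0$, so $|Y_x|=|Y_y|$ at this point. Hence $\nabla Y$ is bounded on the set of such points near $0$, which proves the lemma.
\end{proof}

The second lemma is a maximum principle with an exceptional set; compare Dahlberg \cite{Dahlberg}. We include the short proof.

\begin{lemma}\label{lem:PL}
Let $A\subset\R$ be a compact set with $\Hcal^h(A)=0$, and let $u$ be subharmonic on the upper half-plane. Assume that $u(z)\le C+\log(1/\Im z)$ near $A$, and that $\limsup u\le M$ at every point of $(\R\cup\{\infty\})\setminus A$. Then $u\le M$.
\end{lemma}

\begin{proof}
We may assume that $M=0$ and $C\ge0$. To an interval $I=(a,b)$ of length $\ell\le1/e$ we associate the function
\[
	v_I(z)=\frac2\pi\Big(C+\log\frac1\ell\Big)\arg\frac{z-b}{z-a}
	+\log\Big|1+\frac{i\ell}{z-a}\Big|+\log\Big|1+\frac{i\ell}{z-b}\Big|,
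\]
with the argument taken in $(0,\pi)$. It is positive and harmonic on the upper half-plane, and $v_I(z)\le C'h(\ell)/\Im z$ with $C'$ independent of $I$. On the semicircle with diameter $I$ the argument equals $\pi/2$ and $\Im z=|z-a||z-b|/\ell$. Therefore, on this semicircle,
\[
	v_I(z)\ge C+\log\frac1\ell+\log\frac\ell{|z-a|}+\log\frac\ell{|z-b|}=C+\log\frac1{\Im z}.
\]

Given a small $\delta>0$, cover $A$ by finitely many open intervals $I_j$ which meet $A$ and whose lengths $\ell_j\le 1/e$ satisfy $\sum_jh(\ell_j)<\delta$. Remove from the upper half-plane the closed half-discs with diameters $\overline{I_j}$. The subharmonic function $u-\sum_jv_{I_j}$ has nonpositive upper limit at every boundary point of the remaining open set, including $\infty$, so it is nonpositive there. A given point $z$ lies in this set when $\delta$ is small, and then $u(z)\le C'\delta/\Im z$. Let $\delta\to0$.
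\end{proof}

\begin{proof}[Proof of Theorem \ref{th:curve}\,{\rm(i)}]
We work in a local coordinate. Let $X\colon V\setminus E\to\R^n$ be a bounded conformal harmonic map, and let $p\in E\cap V$. Since $\Hcal^h(E)=0$, the set $E$ has length zero. By Lemma \ref{lem:gaps} there is a short compact arc $J\subset\Gamma\cap V$, with $p$ in its relative interior and with endpoints outside $E$, such that $\nabla X$ is bounded on $J\setminus E$.

On each side of $\Gamma$ choose a smoothly bounded Jordan domain $\Omega\Subset V$ with $\overline\Omega\cap\Gamma=J$. The function $u=\log^+|\di X|$ is subharmonic on $\Omega$. It is continuous on $\overline\Omega\setminus E$ and bounded on $b\Omega\setminus E$, and
\[
	u(z)\le C+\log\frac1{\operatorname{dist}(z,b\Omega)},\qquad z\in\Omega.
\]
Map $\Omega$ conformally onto the upper half-plane, sending a point of $b\Omega\setminus J$ to infinity. By the Kellogg--Warschawski theorem \cite[Ch.\ 3]{Pommerenke}, this map is bi-Lipschitz near $J$. Lemma \ref{lem:PL} thus applies and shows that $u$ is bounded on $\Omega$.

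So the holomorphic map $\di X$ is bounded on $D\setminus E$ for a small disc $D$ around $p$. Closed sets of length zero are removable for bounded holomorphic functions by Painlev\'e's theorem, and hence $\di X$ extends holomorphically to $D$. The harmonic map $2\Re\int\di X\,dz$ on $D$ differs from $X$ by a constant on the connected set $D\setminus E$. This gives the required extension.
\end{proof}

\section{Completion of the proofs of Theorem \ref{th:curve} and Corollary \ref{co:CY}}\label{sec:examples}

\noindent The examples are obtained by prescribing the third coordinate and taking a Gauss map without zeros or poles. A reflection closes all the periods at once.

\begin{lemma}\label{lem:example}
Let $A\subset\R$ be a compact set with $\Hcal^h(A)>0$. There is a conformal minimal immersion $X\colon\C\setminus A\to\R^3$ which is bounded on bounded sets and does not extend harmonically to $\C$.
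\end{lemma}

\begin{proof}
By Frostman's lemma \cite[\S II]{Carleson}, the set $A$ supports a nonzero finite positive measure $\mu$ with $\mu(B(x,t))\le h(t)$ for all $x$ and all $t\le1/e$. Hence $\mu(B(x,t))\le Ct\log(e+1/t)$ for all $t>0$. The function
\[
	f(z)=\int\frac{d\mu(\xi)}{\xi-z}
\]
is holomorphic on $\C\setminus A$ and real on $\R\setminus A$. For $y\ne0$ it satisfies
\[
	|\Im f(x+iy)|\le\frac C{|y|}\sum_{k\ge0}4^{-k}\mu\big(B(x,2^k|y|)\big)\le C'\log\Big(e+\frac1{|y|}\Big).
\]
Multiplying $\mu$ by a small constant, we may assume that $C'\le1/2$. Then
\begin{equation}\label{eq:growth}
	\max\{|\cos f|,|\sin f|\}\le e^{|\Im f|}\le\big(e+|y|^{-1}\big)^{1/2}.
\end{equation}

On the upper half-plane define
\[
	X(z)=\Big(\Re\int_i^z\cos f\,d\zeta,\ \Re\int_i^z\sin f\,d\zeta,\ \Im z\Big).
\]
The first two components continue harmonically across each interval of $\R\setminus A$. Their normal derivatives vanish there, because $f$ is real. Their continuation across any such interval is therefore the even reflection. So $X$ extends to a single-valued harmonic map on the connected set $\C\setminus A$, and
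\[
	2\di X=(\cos f,\ \sin f,\ -i).
\]
This vector is null and nowhere zero, so $X$ is a conformal minimal immersion. The right-hand side of \eqref{eq:growth} is locally integrable in $y$, and integration along vertical segments shows that $X$ is bounded on bounded sets.

Suppose that $X$ extends harmonically to $\C$. Then $e^{if}$ and $e^{-if}$ extend to entire functions, and hence so do $f'$ and $f$. Since $f$ vanishes at infinity, we get $f=0$. This contradicts $\lim_{z\to\infty}zf(z)=-\mu(A)\ne0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:curve}\,{\rm(ii)}]
A real analytic curve is covered by countably many bounded coordinate discs in which it is a real diameter. One of them, say $V$, contains a compact subset $A$ of $E$ with $\Hcal^h(A)>0$. Restrict the immersion given by Lemma \ref{lem:example} to $V\setminus E$. Since $V\setminus E$ is dense in $V$, a harmonic extension of this restriction to $V$ would extend the immersion across $A$, which is impossible.
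\end{proof}

\begin{proof}[Proof of Corollary \ref{co:CY}]
Let $X$ be the immersion, and take a point $p\in E\cap V$. In both cases we argue by contradiction and find a divergent path of finite length.

If $\Hcal^\beta(E\cap V)=0$, then $X$ extends smoothly to $V$ by Theorem \ref{th:dimension}. In a coordinate disc around $p$, follow the segment from a point outside $E$ towards $p$ until it first meets $E$. This path diverges in $R\setminus E$, and its image has finite length.

If $E\cap V$ has length zero and lies on a smooth curve $\Gamma$, then there are points of $\Gamma\setminus E$ arbitrarily close to $p$. Follow $\Gamma$ from such a point towards $p$ until it first meets $E$. By Lemma \ref{lem:gaps}, the image of this divergent path has finite length.
\end{proof}

\begin{remark}
For bounded harmonic or holomorphic functions, a compact set $A\subset\R$ is removable if and only if all such functions on $\C\setminus A$ are constant. This equivalence fails for minimal surfaces. Let $A$ have length zero, and let $X\colon\C\setminus A\to\R^n$ be a bounded conformal harmonic map. Then $X(z)-X(\bar z)$ has zero boundary values almost everywhere on $\R$, so it vanishes. Hence $X_y=0$ on $\R\setminus A$, conformality gives $\di X=0$ there, and $X$ is constant. Yet $A$ is not removable if $\Hcal^h(A)>0$, and there are Cantor sets of length zero with this property.
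\end{remark}

\end{document}
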